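\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Item}[Thm]{Item}
\newcommand{\C}{\mathbf C}
\newcommand{\E}{\mathbf E}
\newcommand{\top@}{}
\newcommand{\msp}{\operatorname{maxsp}}

\title[C$^*$-simple groups and strict comparison]
{C$^*$-simple groups: \\ strict comparison, amenable radicals, \\ and localisation of norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{C$^*$-simplicity, amenable radical, selflessness, strict comparison,
stable rank one, Assouad--Nagata dimension, Furstenberg boundary.}
\subjclass[2020]{22D25, 46L05, 20F69}

\begin{document}

\begin{abstract}
We show that the reduced C$^*$-algebra of a C$^*$-simple group is selfless,
and so has stable rank one and strict comparison,
whenever norms of convolution operators can be localised
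in balls of polynomial or quasi-polynomial radius.
This covers all groups of finite asymptotic dimension with polynomial control.
For groups of finite Assouad--Nagata dimension and their subgroups, we show moreover that
triviality of the amenable radical, C$^*$-simplicity, and complete selflessness are equivalent.
\par
Both proofs rest on the rigidity of positive vectors
at which a positive convolution operator almost attains its norm.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}\label{intro}

This paper is about the two converse implications in the chain
\[
C^*_r(\Gamma)\ \text{selfless}\ \Longrightarrow\ \Gamma\ \text{is C$^*$-simple}
\ \Longrightarrow\ \Gamma\ \text{has trivial amenable radical}.
\]
Groups are countable. We write $\lambda$ for the left-regular representation,
$C^*_r(\Gamma)$ for the C$^*$-algebra it generates, and $\tau$ for the canonical trace.
A group $\Gamma\ne\{1\}$ is \emph{C$^*$-simple} if $C^*_r(\Gamma)$ is simple.
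Selflessness, due to Robert, is recalled in Section~\ref{reminder};
it implies stable rank one and strict comparison of positive elements \cite{Rob}.

De la Harpe and Pr\'eaux \cite{HaPr} proved C$^*$-simplicity for many groups acting on trees
and for many $3$-manifold groups, and they recalled the question of whether the second implication
can be reversed. Le Boudec showed that in general it cannot \cite{LB17}.
Whether the first one can be reversed is Problem XCI of \cite{STW}.
We reverse both under hypotheses on the large-scale geometry of $\Gamma$.
No action on a tree, no free subgroup and no rapid decay is assumed.

\begin{itemize}
\item[$\bullet$]
A \emph{length function} is a map $|\cdot|:\Gamma\to[0,\infty)$ with $|1|=0$,
$|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$, whose balls $B_r=\{g:|g|\le r\}$
satisfy $|B_r|\le e^{br}$ for some $b$ and all $r\ge1$.
\end{itemize}
Word lengths and their restrictions to subgroups are examples.
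We use the distance $d(y,z)=|yz^{-1}|$, and we denote by $P_r$ the projection onto $\ell^2(B_r)$.
For a self-adjoint operator $a$, let $\msp(a)$ be the maximum of its spectrum.
\begin{itemize}
\item[$\bullet$]
A number $R$ is a \emph{localisation radius} for $(\ell,\delta)$ if
\[
\msp(a)\ \le\ \msp\big(P_Ra|_{\ell^2(B_R)}\big)+\delta\|a\|
\]
for every self-adjoint $a\in\C[\Gamma]$ supported in $B_\ell$.
It is a \emph{complete} one if the same holds with matrix coefficients of every size.
\item[$\bullet$]
A length function is [\emph{completely}] \emph{tame} if there is a non-decreasing function $\kappa$
on $[2,\infty)$ such that $\kappa(r)$ is a [complete] localisation radius for $(r,1/r)$,
such that $\kappa(r)\ge r^2$, and such that each iterate $\kappa\circ\cdots\circ\kappa$ is $e^{o(r)}$.
A group is [\emph{completely}] \emph{tame} if each of its finitely generated subgroups
has such a length function.
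\item[$\bullet$]
A metric space has \emph{finite asymptotic dimension with control} $\chi$ if, for some $D$ and all $r\ge1$,
it is covered by $D+1$ families of sets of diameter at most $\chi(r)$,
distinct sets of one family being at distance at least $r$.
Its (asymptotic) \emph{Assouad--Nagata dimension} is finite if one can take $\chi(r)=O(r)$.
\end{itemize}
Any polynomial or quasi-polynomial bound $\kappa(r)=\exp(C(\log r)^C)$ is allowed in the definition of tameness.
Complete localisation radii exist in every finitely generated exact group \cite{Sako},
so complete tameness is a quantitative form of exactness.

\begin{Thm}\label{main}
Let $\Gamma\ne\{1\}$ be a countable group.
\par
(i) If $\Gamma$ is C$^*$-simple and tame, then $C^*_r(\Gamma)$ is selfless;
in particular it has stable rank one and strict comparison.
If $\Gamma$ is C$^*$-simple and completely tame, then $C^*_r(\Gamma)$ is completely selfless.
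\par
(ii) Suppose that each finitely generated subgroup of $\Gamma$ has a length function
of finite asymptotic dimension with control $O(r^a)$, for some $1\le a<\sqrt2$.
Then $\Gamma$ is C$^*$-simple if and only if its amenable radical is trivial.
\end{Thm}

\begin{Cor}\label{corAN}
Let $\Gamma\ne\{1\}$ be a subgroup of a finitely generated group of finite Assouad--Nagata dimension,
or more generally a group acting properly on a connected graph of bounded degree
and of finite Assouad--Nagata dimension. The following are equivalent:
\begin{itemize}
\item[(a)] the amenable radical of $\Gamma$ is trivial;
\item[(b)] $\Gamma$ is C$^*$-simple;
\item[(c)] $C^*_r(N)$ is completely selfless for every subnormal subgroup $N\ne\{1\}$ of $\Gamma$.
\end{itemize}
\end{Cor}

Finiteness of the Assouad--Nagata dimension is invariant under quasi-isometry and under finite products.
It holds for trees and for symmetric spaces of non-compact type \cite{LaSc},
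for fundamental groups of closed $3$-manifolds \cite{MaSi},
and for buildings of finite rank and arbitrary type \cite{BCGO}.
Thus Corollary~\ref{corAN} applies to every subgroup of every finitely generated group
quasi-isometric to a finite product of such spaces.

\begin{Cor}\label{corpoly}
Let $G$ be a finitely generated group and let $\Gamma$ be a C$^*$-simple subgroup of $G$.
\par
(i) If $G$ has finite asymptotic dimension with polynomial or quasi-polynomial control,
then $C^*_r(\Gamma)$ is completely selfless.
\par
(ii) Suppose that there are $C>0$ and $\gamma<1$ such that $\|\lambda(a)\|\le\exp(Cr^\gamma)\|a\|_2$
for all $r\ge1$ and all $a\in\C[G]$ supported in $B_r$. Then $C^*_r(\Gamma)$ is selfless.
\end{Cor}

Here is how these statements compare with earlier work.
Selflessness was proved for acylindrically hyperbolic groups with rapid decay and trivial finite radical
in \cite{AGKP}, for groups with a topologically free extreme boundary
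or with a Powers-type partition property in \cite{Oza},
and for linear groups with trivial amenable radical in \cite{Vig}.
The closest result is due to Amrutam, Chen and Wasilewski \cite{ACW}.
They reverse both implications for finitely generated groups with rapid decay;
the second one had been reversed for these groups by Barnett, Gondek and Kalantar (see \cite{ACW}).
Claim (i) of Theorem~\ref{main} contains the first of these two results.
Unlike rapid decay, our hypotheses tolerate amenable subgroups of exponential growth,
such as those found in Baumslag--Solitar groups, in Sol-manifold groups and in non-uniform lattices.
Claim (ii) is not comparable with the rapid decay case.
Some restriction on the control is necessary there,
since Le Boudec's counterexamples include groups of asymptotic dimension one \cite{LB16,LB17}.
We do not solve Problem XCI for arbitrary groups; see Section~\ref{end}.

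The two proofs start from one observation.
Let $\mu\ge0$ be a symmetric finitely supported function, and let $w\ge0$ be a unit vector
with $\langle\lambda(\mu)w,w\rangle$ close to $\|\lambda(\mu)\|$.
Averaging $w^2$ on the right can only increase each coefficient $\langle\lambda(s)w,w\rangle$,
and there is almost no room for an increase.
Comparisons of this kind underlie the versions of Kesten's theorem in \cite{AGV,Fra},
and the use of a near-extremal vector recalls James' non-distortion argument \cite{Jam}.
Random sums of group elements were used to produce semicircular elements in \cite{ACW}.
Our last step, with a Toeplitz algebra, is Ozawa's \cite{Oza}.

Sections \ref{reminder} and \ref{local} are preliminary.
Section~\ref{radical} proves Claim (ii).
Sections \ref{translates} and \ref{random} prove Claim (i).

\section{\textbf{A reminder on C$^*$-simplicity and selflessness}}\label{reminder}

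The Furstenberg boundary $X$ of $\Gamma$ is a compact $\Gamma$-space which is minimal and strongly proximal.

\begin{Item}\label{facts}
We use the following facts.
\begin{itemize}
\item[(i)] The stabilisers $\Gamma_x$, $x\in X$, are amenable, the fixed point set of any element is clopen,
and the kernel of the action is the amenable radical \cite{BKKO}.
\item[(ii)] A group $\Gamma\neq\{1\}$ is C$^*$-simple if and only if it acts freely on $X$ \cite{KK,BKKO}.
\item[(iii)] If $\Gamma$ is C$^*$-simple then, for $F\subset\Gamma$ finite and $\varepsilon>0$,
there are $t_1,\dots,t_k\in\Gamma$ with
$\sum_{f\in F\smallsetminus\{1\}}\big\|\frac1k\sum_j\lambda(t_j^{-1}ft_j)\big\|\le\varepsilon$ \cite{Haa,Ken}.
\item[(iv)] If $H\le\Gamma$ is amenable, then $\lambda_{\Gamma/H}$ is weakly contained in $\lambda$.
In particular the indicator function of $H$ defines a state on $C^*_r(\Gamma)$.
\end{itemize}
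\end{Item}

Put $A=C^*_r(\Gamma)$ with $\Gamma\ne\{1\}$.
Let $A*\mathcal C$ be the reduced free product of $(A,\tau)$ with $\mathcal C=C([-2,2])$,
equipped with the semicircle law, and let $\mathbf s$ be the identity function in $\mathcal C$.
This free product is simple and has a unique trace \cite{Avi}.
By \cite[Theorem 2.6]{Rob} and \cite{Oza}, we may take the following as definitions.
\begin{itemize}
\item[$\bullet$]
$A$ is \emph{selfless} if the diagonal embedding of $A$ in a norm ultrapower $A^{\mathcal U}$
extends to a trace-preserving embedding of $A*\mathcal C$.
\item[$\bullet$]
$A$ is \emph{completely selfless} if this extension can be chosen so that the induced map
$E\otimes(A*\mathcal C)\to(E\otimes A)^{\mathcal U}$ is continuous for every unital C$^*$-algebra $E$.
\end{itemize}
Tensor products are minimal.
A \emph{polynomial over $E$} is a finite sum $Q(Y)$ of terms $e\otimes g_0Yg_1\cdots Yg_d$,
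with $e\in E$ and $g_i\in\Gamma$.

\begin{Lemma}\label{toeplitz}
Let $\pi$ be a unital representation of $E\otimes A$.
Let $S$ be an operator which commutes with $\pi(E\otimes1)$ and satisfies
$S^*\pi(1\otimes\lambda(g))S=\tau(\lambda(g))1$ for all $g\in\Gamma$.
Then $\|Q(S+S^*)\|\le\|Q(\mathbf s)\|_{E\otimes(A*\mathcal C)}$ for every polynomial $Q$ over $E$.
\end{Lemma}

\noindent\emph{Proof.}
Consider the correspondence $\ell^2(\Gamma)\otimes(E\otimes A)$ over $E\otimes A$,
on which $e\otimes\lambda(g)$ acts from the left by $\lambda(g)\otimes(e\otimes1)$.
The map $\delta_g\otimes b\mapsto\pi(1\otimes\lambda(g))S\pi(b)$ is a Toeplitz representation of it,
so it factors through the Fock representation \cite[Section 4.6]{BO}.
The Fock representation generates $E\otimes\mathcal T$, where $\mathcal T$ is the algebra obtained for $E=\C$.
Now $\mathcal T$ is the reduced free product of $A$ with the Toeplitz algebra,
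and $A$ and $S+S^*$ generate $A*\mathcal C$ in it; see \cite[Example 4.6.11]{BO} and \cite{Oza}.
\hfill$\square$

\section{\textbf{On the localisation of norms}}\label{local}

Localisation goes back to \cite{CTWY}; for convolution operators and Assouad--Nagata dimension,
see also \cite{DR}. We need to keep track of the dependence on $\delta$.

\begin{Prop}\label{radii}
Let $\Gamma$ be a group with a length function. Let $\ell\ge1$ and $0<\delta\le1$.
\par
(i) Suppose that $\Gamma$ has finite asymptotic dimension with control $\chi$, using $D+1$ families.
Put $r=2(D+1)\ell/\sqrt\delta$. Then $\chi(3r)+2r$ is a complete localisation radius for $(\ell,\delta)$.
\par
(ii) If $\Gamma$ satisfies the inequality of Corollary~\ref{corpoly}.ii,
then $k\ell$ is a localisation radius for $(\ell,\delta)$ whenever $k$ is an integer with
$4C(k\ell)^\gamma\le k\delta$.
\par
(iii) If $R$ is a [complete] localisation radius for $(\ell,\delta)$ in $\Gamma$,
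then $2R$ is one in every subgroup, for the restricted length function.
\end{Prop}

\noindent\emph{Proof.}
(i) Let $(V_j)$ be the cover at scale $3r$, and put $\psi_j=(1-d(\cdot,V_j)/r)_+$.
At each point at most $D+1$ of these functions are non-zero, and one of them equals $1$.
Let $\Phi=(\phi_j)$ be the $\ell^2$-normalisation of $(\psi_j)$.
Normalisation is $1$-Lipschitz outside the open unit ball, so
$\|\Phi(y)-\Phi(z)\|\le\sqrt{2(D+1)}\,d(y,z)/r$.
For any signs $\epsilon_j$, the function $\phi=\sum\epsilon_j\phi_j$ is therefore $2(D+1)/r$-Lipschitz.

Let $a$ be self-adjoint and supported in $B_\ell$, with matrix coefficients.
For finitely supported unit vectors $\xi,\eta$, the function
$t\mapsto\langle e^{it\phi}ae^{-it\phi}\xi,\eta\rangle$
is a trigonometric sum bounded by $\|a\|$, with frequencies at most $2(D+1)\ell/r=\sqrt\delta$.
Bernstein's inequality gives $\|[\phi,[\phi,a]]\|\le\delta\|a\|$.
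The average of $[\phi,[\phi,a]]$ over independent signs is $2(a-\sum\phi_ja\phi_j)$,
as one sees on matrix entries. Hence
\[
\langle a\xi,\xi\rangle\le\sum_j\langle a\phi_j\xi,\phi_j\xi\rangle+\tfrac\delta2\|a\|,
\qquad \sum_j\|\phi_j\xi\|^2=1 .
\]
Each $\phi_j\xi$ is supported in a right translate of $B_{\chi(3r)+2r}$,
and $a$ commutes with right translations. The claim follows.

(ii) Put $c=a+\|a\|\ge0$; we may assume $c\ne0$. Put $\theta=C(k\ell)^\gamma/k$.
Then $\|c^k\delta_1\|\ge e^{-k\theta}\|c\|^k$.
So for some $j<k$ the normalisation $\xi$ of $c^j\delta_1$ satisfies $\|c\xi\|\ge e^{-\theta}\|c\|$.
Then $\langle c\xi,\xi\rangle\ge\|c\xi\|^2/\|c\|\ge\|c\|-4\theta\|a\|$,
and $\xi$ is supported in $B_{k\ell}$.

(iii) If $a$ is supported in a subgroup $H$, it preserves each $\ell^2(Hy)$,
and $B_R\cap Hy\subset(B_{2R}\cap H)y$ for $y\in B_R$.
\hfill$\square$

\medskip
For a non-negative symmetric finitely supported function $\mu$, we have $\msp(\lambda(\mu))=\|\lambda(\mu)\|$,
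and taking absolute values does not decrease $\langle\lambda(\mu)w,w\rangle$.
So if $\mu$ is supported in $B_\ell$ and $R$ is a localisation radius for $(\ell,\delta)$, then
\begin{equation}\label{ground}
\langle\lambda(\mu)w,w\rangle\ge(1-\delta)\|\lambda(\mu)\|
\quad\text{for some unit vector }w\ge0\text{ in }\ell^2(B_R).
\end{equation}
Say that a family $h_1,\dots,h_m$ in $\Gamma$ is
\begin{itemize}
\item[$\bullet$] \emph{independent} if no $h_i$ lies in the subgroup generated by the others.
\end{itemize}

\begin{Lemma}\label{khintchine}
Let $h_1,\dots,h_m\in B_\ell$, let $R$ be a localisation radius for $(\ell,1/4)$, and put $d=|B_R|$.
\par
(i) For independent uniform signs, $\E\|\sum\epsilon_i\lambda(h_i)\|\le4\sqrt{m\log(2d)}$.
\par
(ii) If the $h_i$ are independent and generate an amenable group, then $m\le64\log(2d)$.
\end{Lemma}

\noindent\emph{Proof.}
(i) For self-adjoint $a$ supported in $B_\ell$, localisation applied to $\pm a$ gives
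$\|a\|\le\frac43\|P_RaP_R\|$.
For self-adjoint contractions $A_i$ of size $d$, the matrix Khintchine inequality reads
$\E\|\sum\epsilon_iA_i\|\le\sqrt{2m\log(2d)}$ \cite{Tro}.
Apply this to real and imaginary parts.

(ii) Let $I=\{i:\epsilon_i=1\}$. The indicator function of $\langle h_i:i\in I\rangle$ is a state,
by Item~\ref{facts}.iv, and its value on $\sum\epsilon_i\lambda(h_i)$ is $|I|$.
Hence $m/2\le4\sqrt{m\log(2d)}$.
\hfill$\square$

\section{\textbf{On groups with trivial amenable radical}}\label{radical}

The following proposition holds without any geometric hypothesis.

\begin{Prop}\label{independent}
Let $\Gamma\ne\{1\}$ have trivial amenable radical and not be C$^*$-simple.
There exist $f\in\Gamma$, finite sets $T$ and $\Sigma=\Sigma^{-1}$ in $\Gamma$, and $c>0$
with the following property.
Let $\delta>0$, and let $w\ge0$ be a finitely supported unit vector with
\[
\langle\lambda(1_\Sigma)w,w\rangle\ge\|\lambda(1_\Sigma)\|-\delta .
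\]
Then some amenable subgroup of $\Gamma$ contains an independent family of at least $c/\delta-1$
elements of the form $z^{-1}fz$, with $z\in T\operatorname{supp}(w)$.
\end{Prop}

\noindent\emph{Proof.}
By Item~\ref{facts}, the action on $X$ is faithful, and some element other than $1$
fixes a non-empty clopen set. By minimality, finitely many conjugates of this element
have fixed point sets covering $X$.
Choose a minimal such family and write it $\{f\}\sqcup F'$. Then $F'\ne\emptyset$, and
\begin{equation}\label{cover}
\text{a point of $X$ which is not fixed by $f$ is fixed by some } f'\in F' .
\end{equation}
Some point is moved by all elements of $F'$. So there is a non-empty open set $V$
with $f'V\cap V=\emptyset$ for all $f'\in F'$.
Put $\eta=1/(2+8|F'|)$.
By strong proximality, minimality, and compactness of $\operatorname{Prob}(X)$,
there is a finite set $T$ such that every probability measure on $X$
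has a translate by an element of $T$ giving mass more than $1-\eta$ to $V$. Let
\[
\Sigma=\{t^{-1}f'^{\pm1}t:\ t\in T,\ f'\in F'\}.
\]

\emph{Step 1: $w$ is almost invariant along the loops of every orbit in $X$.}
Fix $x\in X$. For a coset $\mathfrak c\in\Gamma/\Gamma_x$, put
$W(\mathfrak c)=(\sum_{z\in\mathfrak c}w(z)^2)^{1/2}$. By the Cauchy--Schwarz inequality, the numbers
\[
W(\mathfrak c)W(s\mathfrak c)-\sum_{z\in\mathfrak c}w(z)w(sz)
\qquad(s\in\Sigma,\ \mathfrak c\in\Gamma/\Gamma_x)
\]
are non-negative. Their sum is at most $\delta$, because $W$ is a unit vector and
$\|\lambda_{\Gamma/\Gamma_x}(1_\Sigma)\|\le\|\lambda(1_\Sigma)\|$.
If $s\mathfrak c=\mathfrak c$, the number equals $\frac12\sum_{z\in\mathfrak c}(w(z)-w(sz))^2$.
Consequently, for $t\in T$, $f'\in F'$ and $v=\lambda(t)w$,
\begin{equation}\label{loops}
\sum_{z\,:\,f'zx=zx}\big(v(z)-v(f'z)\big)^2\le2\delta .
\end{equation}

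\emph{Step 2: a measure which contracts $X$ uniformly.}
Fix $x_0\in X$ and put $V_0=\{z\in\Gamma:zx_0\in V\}$.
Choose $t\in T$ such that, for $v=\lambda(t)w$, the probability measure $v^2$
gives mass more than $1-\eta$ to $V_0$. Let
\[
Z=\{z\in V_0:\ v(f'z)\le v(z)/2\ \text{ for all }f'\in F'\}.
\]
Since $f'V_0\cap V_0=\emptyset$, the mass of $V_0\smallsetminus Z$ is at most
$4\sum_{f'}\sum_{z\in V_0}v(f'z)^2\le4|F'|\eta$.
So $Z$ has mass at least $1/2$. Let $\nu$ be the measure $v^2$ conditioned on $Z$.
On $Z$ we have $v(z)^2\le4(v(z)-v(f'z))^2$. Thus \eqref{cover} and \eqref{loops} give
\begin{equation}\label{contract}
\nu\{z:\ z^{-1}fz\ \text{moves}\ x\}\le\varepsilon:=16|F'|\delta
\qquad\text{for every }x\in X .
\end{equation}

\emph{Step 3: independence.}
Choose $y\in X$ moved by $f$. Let $z_1,\dots,z_M$ be independent random elements with law $\nu$,
where $M=\lfloor1/(2\varepsilon)\rfloor$.
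Put $h_i=z_i^{-1}fz_i$ and $x_i=z_i^{-1}y$, so that $h_i$ moves $x_i$.
Call $j$ \emph{good} if $h_j$ fixes $x_0$ and all $x_i$ with $1\le i\le M$, $i\ne j$.
By \eqref{contract}, each $j$ is good with probability at least $1-M\varepsilon\ge1/2$.
So for some outcome at least $M/2$ indices are good.
The corresponding $h_j$ lie in the amenable group $\Gamma_{x_0}$.
They are independent, since each of them moves a point fixed by all the others.
We can take $c=1/(64|F'|)$.
\hfill$\square$

\medskip\noindent
\textbf{Proof of Claim (ii) of Theorem~\ref{main}.}
A C$^*$-simple group has trivial amenable radical, by Item~\ref{facts}.
Suppose that $\Gamma$ has trivial amenable radical and is not C$^*$-simple.
Take $f,T,\Sigma$ from Proposition~\ref{independent}. Equip the subgroup they generate
with a length function as in the hypothesis; norms of convolution operators
are the same in this subgroup as in $\Gamma$.
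Let $\delta\to0$.
By \eqref{ground} and Proposition~\ref{radii}.i, we can take $w$ supported in a ball of radius $O(\delta^{-a/2})$.
We obtain $c/\delta-1$ independent elements of length $O(\delta^{-a/2})$ in an amenable subgroup.
By Lemma~\ref{khintchine}.ii and Proposition~\ref{radii}.i, their number is $O(\delta^{-a^2/2})$.
This is impossible, since $a^2<2$.
\hfill$\square$

\section{\textbf{Many almost disjoint translates}}\label{translates}

In this section and the next, $\Gamma$ is C$^*$-simple and tame.
Fix a finite symmetric set $F\ni1$ and $0<\varepsilon<1$,
and take $t_1,\dots,t_k$ from Item~\ref{facts}.iii.
Since $\Gamma$ is not amenable, there is a symmetric finitely supported probability measure $\beta$
with $\rho=\|\lambda(\beta)\|<1$.
Let $\Lambda$ be the subgroup generated by $F$, the $t_j$ and the support of $\beta$.
Equip it with a tame length function, with associated function $\kappa$;
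if $\Gamma$ is completely tame, choose a completely tame one.
We work in $\Lambda$.

Let $M$ be an integer tending to infinity, all previous data being fixed.
\begin{itemize}
\item[$\bullet$]
A positive quantity is \emph{slow} if, for large $M$, it is bounded by a fixed iterate of $\kappa$
evaluated at $\log M$.
\end{itemize}
Constants and $\log M$ are slow. Sums, products and images under $\kappa$ of slow quantities are slow,
because $\kappa(r)\ge r^2$. Slow quantities are $M^{o(1)}$.

For an integer $N$, let $\mathcal I$ be the set of triples $(i,i',f)$
with $1\le i,i'\le N$, $f\in F$ and $(i',f)\ne(i,1)$.

\begin{Prop}\label{weights}
For large $M$ there exist an even integer $N$ with $\sqrt M\le N\le M$,
elements $v_1,\dots,v_N$ and a probability measure $\alpha$ in a ball of slow radius,
and functions $\varphi_1,\dots,\varphi_N:\Lambda\to[0,\,4|F|^2N^2/\varepsilon]$, such that
\begin{align}
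\sum_{(i,i',f)\in\mathcal I}|\langle\lambda(f)\zeta_{i'},\zeta_i\rangle|
&\le\frac12\sum_{i}\sum_z\varphi_i(z)|\zeta_i(z)|^2
&&\text{for all }\zeta_i\in\ell^2(\Lambda),\label{W1}\\
\sum_i\sum_t\alpha(t)\varphi_i(v_ity)&\le7\varepsilon N
&&\text{for all }y\in\Lambda.\label{W2}
\end{align}
\end{Prop}

\noindent\emph{Proof.}
\emph{Step 1: a set with almost optimal norm.}
Let $n=O(\log M)$ satisfy $M\rho^n\le1$, and let $u_1,\dots,u_M$ be independent with law $\beta^{*n}$.
They have slow length. By symmetrisation and Lemma~\ref{khintchine}.i,
\[
\E\Big\|\sum_c\lambda(u_c)\Big\|\le M\rho^n+8\sqrt{M\log(2d)},
\]
where $\log(2d)$ is slow. So we can fix the $u_c$ with $\|\sum_c\lambda(u_c)\|^2\le MD$, where $D\ge1$ is slow.
Put $N=2\lfloor\varepsilon M/(2|F|D)\rfloor$.
For large $M$ we have $N\ge\varepsilon M/(2|F|D)\ge\sqrt M$.

\emph{Step 2: an almost extremal vector.}
Consider the symmetric non-negative function
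\[
\mu=\sum_{c,c'\le M}\ \sum_{j,j'\le k}\ \sum_{f\in F}\delta_{(t_ju_c)^{-1}f\,t_{j'}u_{c'}},
\qquad\|\lambda(\mu)\|\le|F|k^2MD .
\]
The ratio $\|\lambda(\mu)\|/(\varepsilon N)$ is slow.
By \eqref{ground} there is a unit vector $w\ge0$, supported in a ball of slow radius, with
$\langle\lambda(\mu)w,w\rangle\ge\|\lambda(\mu)\|-\varepsilon N$. Put $\alpha=w^2$.

For a finitely supported probability measure $p$ on $\Lambda$, define the unit vector
\[
W_p(z)=\Big(\sum_yp(y)\,w(zy^{-1})^2\Big)^{1/2}.
\]
By the Cauchy--Schwarz inequality, $\langle\lambda(s)W_p,W_p\rangle\ge\langle\lambda(s)w,w\rangle$ for every $s$.
On the other hand $\langle\lambda(\mu)W_p,W_p\rangle\le\|\lambda(\mu)\|$. Therefore
\begin{equation}\label{rigid}
\langle\lambda(\mu')W_p,W_p\rangle\le\langle\lambda(\mu')w,w\rangle+\varepsilon N
\qquad\text{for all $p$ and all }0\le\mu'\le\mu .
\end{equation}

\emph{Step 3: a sparse subfamily, chosen after $w$.}
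Choose distinct indices $c_1,\dots,c_N\le M$ uniformly at random.
Independently, choose $j_1,\dots,j_N\le k$ independent and uniform. Put
\[
v_i=t_{j_i}u_{c_i},\qquad\mu'=\sum_{(i,i',f)\in\mathcal I}\delta_{v_i^{-1}fv_{i'}}\ \le\ \mu .
\]
In the expectation of $\langle\lambda(\mu')w,w\rangle$, the terms with $i=i'$ contribute at most $\varepsilon N$,
by the choice of the $t_j$. The terms with $i\ne i'$ contribute at most
\[
(N/M)^2k^{-2}\|\lambda(\mu)\|\le N^2|F|D/M\le\varepsilon N .
\]
Fix an outcome with $\langle\lambda(\mu')w,w\rangle\le2\varepsilon N$. By \eqref{rigid},
\begin{equation}\label{disjoint}
\sum_{(i,i',f)\in\mathcal I}\langle\lambda(fv_{i'})W_p,\lambda(v_i)W_p\rangle\le3\varepsilon N
\qquad\text{for all }p .
\end{equation}

\emph{Step 4: linearisation.}
Put $L=2|F|N/\varepsilon$. To a family $\theta$ of functions
$\theta_\sigma:\Lambda\to[1/L,L]$, $\sigma\in\mathcal I$, associate
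\[
\varphi_i(z)=\sum_{\sigma=(i,i',f)}\theta_\sigma(z)+\sum_{\sigma=(i'',i,f)}\frac1{\theta_\sigma(fz)} .
\]
Then $\varphi_i\le2|F|NL=4|F|^2N^2/\varepsilon$,
and \eqref{W1} follows from the inequality $2ab\le\theta a^2+b^2/\theta$. Set
\[
\Psi(\theta,p)=\sum_yp(y)\sum_{i,t}\alpha(t)\varphi_i(v_ity)
=\sum_{\sigma=(i,i',f)}\sum_z\Big(\theta_\sigma(z)a_\sigma(z)^2+\frac{b_\sigma(z)^2}{\theta_\sigma(z)}\Big),
\]
where $a_\sigma=\lambda(v_i)W_p$ and $b_\sigma=\lambda(fv_{i'})W_p$.
For any $a,b\ge0$ there is $\theta\in[1/L,L]$ with $\theta a^2+b^2/\theta\le2ab+(a^2+b^2)/L$:
take the point of this interval closest to $b/a$.
So \eqref{disjoint} gives, for each $p$,
\[
\min_\theta\Psi(\theta,p)\le6\varepsilon N+2|F|N^2/L=7\varepsilon N .
\]
The function $\Psi$ is affine in $p$. It is convex and continuous in $\theta$,
which ranges over a compact convex product of intervals.
By the minimax theorem \cite{Fan}, one $\theta$ serves for all $p$. Dirac measures $p$ give \eqref{W2}.
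\hfill$\square$

\section{\textbf{Random sums and creation operators}}\label{random}

We keep the notation of Section~\ref{translates}.
An operator on $\ell^2(\Lambda)$ has \emph{propagation at most $\ell$}
if its matrix entries vanish at pairs of points at distance more than $\ell$.
The following orientation lemma is of the kind used for Littlewood functions; compare \cite{GGMT}.

\begin{Lemma}\label{order}
Let $\vartheta$ be a symmetric finitely supported probability measure on $\Lambda$.
There is a total order $\prec$ on $\Lambda$ with
$\vartheta\{g:gy\preceq y\}\le\|\lambda(\vartheta)\|$ for all $y\in\Lambda$.
\end{Lemma}

\noindent\emph{Proof.}
For a finite set $Y\ne\emptyset$, the average of $\vartheta\{g:gy\in Y\}$ over $y\in Y$ is
$\langle\lambda(\vartheta)1_Y,1_Y\rangle/|Y|\le\|\lambda(\vartheta)\|$.
Declare a point where this quantity is smallest to be the largest point of $Y$, remove it, and continue.
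Then let $Y$ exhaust $\Lambda$, and use the compactness of the space of total orders.
\hfill$\square$

\begin{Prop}\label{creation}
Let $K\ge1$. There exist $\ell\ge2$ with $F\subset B_\ell$,
a self-adjoint $s\in\C[\Lambda]$ supported in $B_\ell$,
and an operator $S$ of propagation at most $\ell$ such that, for $r=\kappa(K\ell)+K\ell$,
\[
\|S^*\lambda(f)S-\tau(\lambda(f))P_r\|\le18\varepsilon\quad(f\in F),
\qquad\|(s-S-S^*)P_{r-\ell}\|\le\varepsilon .
\]
\end{Prop}

\noindent\emph{Proof.}
Take $N,v_i,\alpha,\varphi_i$ from Proposition~\ref{weights}, with $M$ large.
Put $N_0=N/2$, $m=N^5$ and $q=\lfloor N^{1/3}\rfloor$.
Choose $n=O(\log M)$ with $\rho^n\le N^{-10}$, and let $\nu=\alpha*\beta^{*n}*\check\alpha$,
where $\check\alpha(t)=\alpha(t^{-1})$. The measure $\nu$ is symmetric.
For $j\le m$, choose independently $g_j$ with law $\nu$,
$c_j$ uniform in $\{1,\dots,N_0\}$, and $c_j'$ uniform in $\{N_0+1,\dots,N\}$. Put
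\[
h_j=v_{c_j}\,g_j\,v_{c'_j}^{-1},\qquad h_{m+j}=h_j^{-1},\qquad c_{m+j}=c'_j,
\qquad s=\frac1{\sqrt{2m}}\sum_{j=1}^{2m}\lambda(h_j).
\]
Fix a slow number $\ell\ge2$ with $F\subset B_\ell$ and
$\ell\ge2\max_i|v_i|+\max_{g\in\operatorname{supp}\nu}|g|$.
Then $r+\ell$ is slow, so that $\Omega=B_{r+\ell}$ satisfies $\log|\Omega|\le N^{1/4}$ for large $M$.

Let $\vartheta$ be the average of the laws of $h_1$ and $h_1^{-1}$.
Then $\|\lambda(\vartheta)\|\le N^{-10}$. Let $\prec$ be the order given by Lemma~\ref{order}.
An \emph{edge} is a pair $(y,j)$ with $y\in\Lambda$ and $j\le2m$.
It has \emph{source} $y$, \emph{terminus} $h_jy$ and \emph{colour} $c_j$.
It is \emph{ascending} if $y\prec h_jy$.
An ascending edge is \emph{crowded} if another ascending edge has the same terminus and the same colour.

\medskip
\emph{Step 1.} We claim that the following hold with probability tending to $1$ as $M\to\infty$.
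\begin{itemize}
\item[(a)] No $h_j$ equals $1$, and for each $z\in\Omega$ at most $2q$ indices $j$ satisfy $h_jz\preceq z$.
\item[(b)] For each $y\in B_r$, we have $\frac1{2m}\sum_j\varphi_{c_j}(h_jy)\le15\varepsilon$.
\item[(c)] Each $y\in B_r$ is the source of at most $8qm/N_0$ crowded edges.
\end{itemize}
We treat the indices $j\le m$. The other half is treated in the same way,
since $h_j^{-1}=v_{c'_j}g_j^{-1}v_{c_j}^{-1}$, and it uses different colours.

For (a), each event $h_jz\preceq z$ has probability at most $2N^{-10}$, and so has the event $h_j=1$.
Hence at least $q$ of the $m$ independent events occur with probability at most $(2mN^{-10})^q\le N^{-q}$.
Moreover $|\Omega|N^{-q}\to0$.

For (b), write $g_j=tg'$, where $t$ has law $\alpha$ and is independent of $g'$.
Then \eqref{W2} gives $\E\,\varphi_{c_j}(h_jy)\le7\varepsilon N/N_0=14\varepsilon$.
By Hoeffding's inequality, the average over $j\le m$ exceeds $15\varepsilon$ with probability at most
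$\exp(-\varepsilon^4N/(8|F|^4))$. This is $o(1/|\Omega|)$.

For (c), define for $z\in\Omega$
\[
J(z)=\{j\le m:\ v_{c'}g_j^{-1}z\preceq v_cz\ \text{ for some }c\le N_0<c'\}.
\]
This set depends only on the $g_j$.
For fixed $c,c'$, the defining event is the event $h_j^{-1}(v_cz)\preceq v_cz$
conditioned on $(c_j,c'_j)=(c,c')$. So it has probability at most $2N_0^2N^{-10}$.
Thus $j\in J(z)$ with probability at most $N^{-6}$.
As in (a), with probability tending to $1$ we have $|J(z)|\le q$ for all $z\in\Omega$.
Condition on all the $g_j$ and $c'_j$, assuming this bound.

Fix $y\in B_r$, and put $z_j=g_jv_{c'_j}^{-1}y\in\Omega$.
If $(y,j)$ is crowded, there is $j'\in J(z_j)\smallsetminus\{j\}$ with $c_{j'}=c_j$.
Join $j$ to each element of $J(z_j)\smallsetminus\{j\}$.
This graph on $\{1,\dots,m\}$ has an orientation with out-degrees at most $q$,
so its vertices can be partitioned into $2q+1$ sets containing no edge.
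Let $I$ be one of these sets, and condition also on the $c_{j'}$ with $j'\notin I$.
For $j\in I$, the events ``$c_j=c_{j'}$ for some $j'\in J(z_j)\smallsetminus\{j\}$''
are then independent, each of probability at most $q/N_0$.
By Hoeffding's inequality, more than $(q|I|+m)/N_0$ of them occur with probability at most $\exp(-2m/N_0^2)$.
Summing over the sets $I$ bounds the number of crowded edges $(y,j)$ with $j\le m$ by $4qm/N_0$.
A union bound over $I$ and $y$ proves (c).

\medskip
\emph{Step 2.} Fix an outcome satisfying (a), (b) and (c).
Let $e_{z,y}$ denote the matrix units. Call an edge \emph{good} if its source is in $B_r$
and it is ascending and not crowded. Define
\[
S_i=\frac1{\sqrt{2m}}\sum_{(y,j)\text{ good},\ c_j=i}e_{h_jy,\,y},\qquad S=\sum_{i=1}^NS_i .
\]
Then $S=SP_r$. Let $\xi$ be a unit vector in $\ell^2(B_r)$, and put $\zeta_i=S_i\xi$.
Each point is the terminus of at most one good edge of each colour. Therefore
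\[
\sum_i\|\zeta_i\|^2=\sum_y|\xi(y)|^2\,\frac{|\{j:(y,j)\text{ is good}\}|}{2m}\in[1-\varepsilon,1]
\]
for large $M$, by (a) and (c). For the same reason, (b) gives
\[
\sum_{i,z}\varphi_i(z)|\zeta_i(z)|^2\le\sum_y|\xi(y)|^2\,\frac1{2m}\sum_j\varphi_{c_j}(h_jy)\le15\varepsilon .
\]
By \eqref{W1}, we get $|\langle\lambda(f)S\xi,S\xi\rangle-\tau(\lambda(f))|\le9\varepsilon$ for $f\in F$.
The norm of an operator is at most twice its numerical radius, so the first inequality follows.

Finally, let $\Delta=(2m)^{-1/2}\sum e_{h_jy,y}$, summed over the crowded edges with source in $B_r$.
Exactly one of an edge and its reverse is ascending. Hence
\[
sP_{r-\ell}=(S+\Delta+S^*+\Delta^*)P_{r-\ell}.
\]
Among the edges which occur in $\Delta$, at most $8qm/N_0$ have a given source, by (c),
and at most $2q$ have a given terminus, by (a).
The Schur test gives $\|\Delta\|^2\le8q^2/N_0$, which tends to $0$.
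\hfill$\square$

\medskip\noindent
\textbf{Proof of Claim (i) of Theorem~\ref{main}.}
Let $F_1\subset F_2\subset\cdots$ be finite symmetric sets which contain $1$ and exhaust $\Gamma$.
For $K\ge2$, apply Proposition~\ref{creation} with $F=F_K$ and $\varepsilon=1/K$.
We obtain $\Lambda_K$, $\kappa_K$, $\ell_K$, $s_K$ and $S_K$, and the $S_K$ are uniformly bounded.
Let $E=\C$ if $\Gamma$ is tame, and let $E\subset B(\mathcal H)$ be any unital C$^*$-algebra
if $\Gamma$ is completely tame. In the second case localisation holds with coefficients in $E$,
by compression to finite-dimensional subspaces of $\mathcal H$.

Fix a free ultrafilter $\mathcal U$, and form the ultraproduct of the spaces $\mathcal H\otimes\ell^2(\Lambda_K)$.
Let $\mathcal K$ be the closure of the set of classes of bounded sequences $(\xi_K)$ such that,
for some $i$ independent of $K$, the vector $\xi_K$ is supported in the ball of radius
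$\kappa_K(K\ell_K)+i\ell_K$.
This space carries a representation of $E\otimes A$, and it is invariant under $S=(1\otimes S_K)$ and $S^*$.
By Proposition~\ref{creation}, the restriction of $S$ to $\mathcal K$ satisfies the hypothesis of Lemma~\ref{toeplitz}.

Let $Q$ be a polynomial over $E$. For large $K$, the element $Q(s_K)^*Q(s_K)$ is supported in the ball
of radius $K\ell_K$. So there is a unit vector $\xi_K$, supported in the ball of radius $\kappa_K(K\ell_K)$, with
\[
\|Q(s_K)\xi_K\|^2\ge(1-2/K)\,\|Q(s_K)\|^2 .
\]
Apply the second inequality of Proposition~\ref{creation} to each occurrence of $s_K$ in turn.
It shows that $(Q(s_K)\xi_K)$ is bounded and represents the vector $Q(S+S^*)(\xi_K)$ of $\mathcal K$.
By Lemma~\ref{toeplitz},
\[
\lim_{\mathcal U}\|Q(s_K)\|\le\|Q(\mathbf s)\|_{E\otimes(A*\mathcal C)} .
\]
For $E=\C$, this shows that $(s_K)$ is bounded and that $\mathbf s\mapsto(s_K)$ extends the diagonal embedding
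to a homomorphism $A*\mathcal C\to A^{\mathcal U}$.
This homomorphism is injective and preserves the traces, since $A*\mathcal C$ is simple with a unique trace.
So $A$ is selfless. The inequality for general $E$ is complete selflessness.
Stable rank one and strict comparison follow by \cite[Theorem 3.1]{Rob}.
\hfill$\square$

\section{\textbf{The corollaries, and what remains open}}\label{end}

\noindent\textbf{Proof of Corollary~\ref{corpoly}.}
By Proposition~\ref{radii}, the word length of $G$, restricted to any subgroup,
is completely tame in Case (i) and tame in Case (ii). Apply Theorem~\ref{main}.i.
\hfill$\square$

\medskip\noindent\textbf{Proof of Corollary~\ref{corAN}.}
Choose a vertex $o$ of the graph and put $|g|=d(o,go)$.
This is a length function, because degrees are bounded and the stabiliser of $o$ is finite.
Pulling back covers by $y\mapsto y^{-1}o$, we see that every subgroup of $\Gamma$
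has finite asymptotic dimension with linear control.
Assume (a), and let $N\ne\{1\}$ be subnormal.
Amenable radicals are characteristic, so that of $N$ is trivial.
Hence $N$ is C$^*$-simple by Theorem~\ref{main}.ii,
and $C^*_r(N)$ is completely selfless by Theorem~\ref{main}.i and Proposition~\ref{radii}.i.
Thus (a) implies (c). Selfless algebras are simple \cite{Rob}, so (c) implies (b).
Finally (b) implies (a), by Item~\ref{facts}.
\hfill$\square$

\medskip
Not every C$^*$-simple group is tame.
By Lemma~\ref{khintchine}.ii, a finitely generated group is not tame if its word balls contain
exponentially large independent families generating amenable subgroups.
This happens in any wreath product of a non-trivial finitely generated group with a non-abelian free group.
Our argument uses tameness to ensure that localisation radii are small compared with the number of colours,
and it gives no information when they are exponentially large.
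Problem XCI therefore remains open, and any counterexample must fail to be tame.
We also have no reason to think that the exponent $\sqrt2$ is optimal:
\begin{itemize}
\item[(Q)] \emph{is every non-trivial tame group with trivial amenable radical C$^*$-simple?}
\end{itemize}

\end{document}
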